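\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[The focusing energy-supercritical NLS]{Sharp growth of the critical norm for radial blowup solutions to the focusing energy-supercritical cubic NLS}
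\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $d\geq 6$ and let $u$ be a spherically symmetric solution to $iu_t+\Delta u=-|u|^2u$ with initial data in the critical space $\dot H^{d/2-1}_x$. We prove that if $u$ blows up at a finite time $T$, then its critical norm is bounded below by a multiple of $|\log(T-t)|^{1/2}$ at every time $t$ close to $T$. This rate is attained by solutions of Merle, Rapha\"el, and Rodnianski. We also prove that a global solution of finite mass either scatters or grows polynomially in a Sobolev space below scaling. Neither result assumes a threshold condition or an a priori bound.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing cubic nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=-|u|^2u
\end{equation}
for a complex-valued function $u(t,x)$ on $\R\times\R^d$, with $d\geq 6$.

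The scaling $u(t,x)\mapsto\lambda u(\lambda^2t,\lambda x)$ maps solutions to solutions and preserves the norm of $\dot H^{s_c}_x(\R^d)$, where
\[
s_c:=\tfrac d2-1\geq 2.
\]
Mass and energy both lie below this regularity, so the equation is energy-supercritical. Our subject is the behaviour of the critical norm along spherically symmetric solutions that fail to scatter. We first fix the class of solutions.

\begin{defn}[Solution]
A function $u:I\times\R^d\to\C$ is a \emph{solution} to \eqref{nls} if for every compact interval $J\subset I$ it belongs to $C^0_t\dot H^{s_c}_x(J\times\R^d)$, has
\[
\|u\|_{\dot W(J)}:=\bigl\||\nabla|^{s_c}u\bigr\|_{L^4_tL^{2d/(d-1)}_x(J\times\R^d)}<\infty,
\]
and satisfies the Duhamel formula on $J$. It \emph{scatters} (forward in time) if $\sup I=\infty$ and $e^{-it\Delta}u(t)$ converges in $\dot H^{s_c}_x$ as $t\to\infty$.
\end{defn}

The local theory goes back to Cazenave and Weissler \cite{CW}; for homogeneous spaces see \cite{KV}. It is a contraction argument in $\dot W$ in which the sign of the nonlinearity plays no role.

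\begin{thm}[Local well-posedness]\label{T:local}
Each $u_0\in\dot H^{s_c}_x$ gives rise to a unique solution with $u(0)=u_0$ on a maximal interval $[0,T_+)$. If $\|u\|_{\dot W([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters. If $u_0$ is spherically symmetric, then so is $u$. If $u_0\in L^2_x$, then $\|u(t)\|_2=\|u_0\|_2$ for all $t$.
\end{thm}

This theorem does not say that the critical norm diverges when $T_+<\infty$. For many equations it is nevertheless true that a solution cannot break down while a critical norm stays bounded. The model result is that of Escauriaza, Seregin, and \v Sver\'ak \cite{ESS} for Navier--Stokes. For the defocusing NLS, it was shown by Kenig and Merle \cite{KM} for the cubic equation in $\R^3$ and by Killip and Visan \cite{KV} for the cubic equation in dimensions $d\geq5$. Bulut \cite{Bu} gave a quantitative version for radial solutions with nonlinearity $|u|^6u$. These proofs rest on Morawetz inequalities, which lose their sign in the focusing case.

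For focusing equations, Merle and Rapha\"el \cite{MR} treated radial solutions in the energy-\emph{sub}critical range $0<s_c<1$, and obtained a lower bound by some positive power of $|\log(T_+-t)|$. For the radial supercritical wave equation in $\R^3$, Duyckaerts, Kenig, and Merle \cite{DKM} proved that the critical norm of a non-scattering solution is unbounded, and Duyckaerts and Roy \cite{DR} proved that it tends to infinity. Their arguments use finite speed of propagation.

For the focusing energy-supercritical NLS, the published results we know of go in the opposite direction. Merle, Rapha\"el, and Rodnianski \cite{MRR} constructed smooth radial blowup solutions for which all norms $\dot H^\sigma_x$ with $0\leq\sigma<s_c$ stay bounded, while
\begin{equation}\label{MRR rate}
\|u(t)\|_{\dot H^{s_c}_x}\sim|\log(T_+-t)|^{1/2}.
\end{equation}
Their hypotheses hold for the cubic equation in many high dimensions, for example $d=14$. Further slowly concentrating solutions were recently constructed by Li \cite{Li}. We are not aware of a published lower bound on the critical norm of a general blowup solution to this equation. Our main result says that \eqref{MRR rate} is the slowest possible rate.

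\begin{thm}[Growth of the critical norm]\label{T:main}
Let $d\geq6$. There exists $c=c(d)>0$ such that every spherically symmetric solution to \eqref{nls} with $T_+<\infty$ satisfies
\[
\liminf_{t\nearrow T_+}\frac{\|u(t)\|_{\dot H^{s_c}_x}}{|\log(T_+-t)|^{1/2}}\geq c.
\]
\end{thm}

For global solutions we can go below scaling. By \cite{MRR}, this is impossible for finite-time blowup. Throughout the paper,
\[
\kappa:=\tfrac1{160d}.
\]

\begin{thm}[Scattering or polynomial growth]\label{T:global}
Let $d\geq6$ and let $u$ be a spherically symmetric solution to \eqref{nls} with $u_0\in H^{s_c}_x$ and $T_+=\infty$. Then either $u$ scatters or
\[
\liminf_{t\to\infty}\,t^{-\kappa/2}\|u(t)\|_{\dot H^{s_c-\kappa}_x}\geq c(d)>0.
\]
\end{thm}

In particular, a radial solution with $H^{s_c}_x$ data whose critical norm is bounded along a single sequence $t_n\nearrow T_+$ is global and scatters.

We have not tried to optimize $\kappa$, and we do not know whether the second alternative in Theorem~\ref{T:global} occurs. The restrictions to spherical symmetry, to the cubic power, and to $d\geq6$ are all needed for the virial inequality in Section~\ref{S:virial}. In particular, the supercritical dimension $d=5$ remains open; see Remark~\ref{R:five}.

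\subsection{Outline of the proof}

Both theorems follow from a regularity criterion which involves the solution at only two times. For a dyadic length $R$, define the frequency envelope
\begin{equation}\label{envelope}
c_R(f):=\sup_{N}\,\min\bigl\{NR,\tfrac1{NR}\bigr\}^{\kappa}\,\|P_Nf\|_{\dot H^{s_c}_x}.
\end{equation}
We measure the future evolution in the scale-invariant space
\[
\X(J):=L^{32}_t\dot H^{s_0,p}_x(J\times\R^d),\qquad s_0:=s_c-\tfrac78,\qquad \tfrac1p:=\tfrac12-\tfrac{15}{16d}.
\]
A solution whose free evolution is small in $\X$ cannot blow up, however large its critical norm; see Lemma~\ref{L:continue}.

\begin{thm}[Regularity from two time slices]\label{T:two}
For each $\eta>0$ there exists $\eps>0$ with the following property. Let $u$ be a spherically symmetric solution to \eqref{nls} on $[t_-,t_+]$ and let $R$ be dyadic with $R^2\leq t_+-t_-$. Suppose that
\[
c_R(u(t_-))\leq\eps\quad\text{and}\quad c_R(u(t_+))\leq\eps.
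\]
Then there exists $t_*\in[t_+-\frac23R^2,t_+-\frac13R^2]$ such that $f:=u(t_*)-e^{i(t_*-t_-)\Delta}u(t_-)$ obeys
\[
\|e^{it\Delta}f\|_{\X([0,R^2])}+\|e^{it\Delta}P_{>1/R}f\|_{\X([0,\infty))}\lsm\eta.
\]
\end{thm}

It follows that, near a blowup time, the envelope of $u(t)$ is bounded below at every scale between $(T_+-t)^{1/2}$ and a fixed $R_0$. Summing over these scales gives Theorem~\ref{T:main}. Counting scales in this way is familiar from \cite{MR} and, for Navier--Stokes, from \cite{BP}.

The proof of Theorem~\ref{T:two} is built on an idea that Killip, Li, Visan, and Zhang \cite{KLVZ} used to classify minimal-mass blowup solutions of the mass-critical NLS; see also \cite{KTV,KVZ,Tao}. One splits the solution into outgoing and incoming waves, follows the former into the future and the latter into the past, and so meets the nonlinearity only at large radii. There, a weighted Strichartz estimate applies. The result is control of derivatives away from the origin, whatever happens near the origin, and this is what a truncated virial identity requires.

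In \cite{KLVZ} the solution is almost periodic and no free wave appears in the Duhamel formula into the future. Here we have neither compactness nor a bound at intermediate times. Instead we retain the two free waves issuing from $u(t_-)$ and $u(t_+)$. In Section~\ref{S:reg} we bound derivatives of $u$ away from the origin in terms of these waves and of the local mass, with polynomial dependence on the latter.

The usual virial identity has no sign in our setting. In Section~\ref{S:virial} we derive one at the level of third derivatives, with weight $|x|^{(d-1)/3}$, which is coercive for data of any size. Its leading terms form the density of the third-order conservation law for the one-dimensional cubic NLS \cite{ZS}. The weight is the one used in generalized Pohozaev identities for radial elliptic equations; see \cite{SW}. Once truncated, this identity controls the solution in a ball by its values near the boundary.

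In Section~\ref{S:two} we combine the two estimates in an induction from large scales to small ones. At large scales, the local mass has too little time to change. At small scales, the virial inequality makes the nonlinearity superlinearly small in $L^1_{t,x}$, and we iterate in the manner of Caffarelli, Kohn, and Nirenberg \cite{CKN}. The time $t_*$ is chosen so that both free waves are small nearby, much as in Bourgain's work \cite{Bo}. Theorems~\ref{T:main} and~\ref{T:global} are deduced in Section~\ref{S:end}.

\section{Preliminaries}

\subsection{Some notation}
Implicit constants in $\lsm$ and $\sim$ depend only on $d$, unless a subscript indicates otherwise. The letters $N,M,R,L,\rho$ denote dyadic numbers, and $n$ denotes an exponent that may be taken arbitrarily large. We set
\[
s:=s_c-\tfrac58\geq\tfrac{11}8\quad\text{and}\quad\gamma:=16\kappa=\tfrac1{10d},\quad\text{so that}\quad\gamma(s+1)<\tfrac1{20}.
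\]

\subsection{Basic harmonic analysis}
Fix a smooth radial nonincreasing function $\varphi$ which equals one for $|x|\leq\frac54$ and vanishes for $|x|\geq\frac32$. Let $\chi(x):=\varphi(x)-\varphi(2x)$, so that $\sum_R\chi(x/R)=1$ for $x\neq0$. The multipliers $P_{\leq N}$ and $P_N$ have symbols $\varphi(\xi/N)$ and $\chi(\xi/N)$. We put $P_{>N}:=1-P_{\leq N}$ and $\tilde P_N:=P_{N/2}+P_N+P_{2N}$.

The size of a function at radius $R$ is measured by the scale-invariant quantity
\[
[f]_{R,\sigma}:=\|\chi f^R\|_{H^\sigma(\R^d)},\qquad\text{where}\quad f^R(x):=Rf(Rx).
\]
For $0\leq\sigma\leq s_c$ we have $[f]_{R,\sigma}\lsm\|f\|_{\dot H^{s_c}_x}$. We write $\langle f\rangle_{R,\sigma}$ for the sum of $[f]_{R',\sigma}$ over $C_0^{-1}R\leq R'\leq C_0R$, where $C_0=C_0(d)$ is a large constant.

We will use the fractional product rule (see \cite{GO}) in the form
\begin{equation}\label{leibniz}
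\bigl\||\nabla|^\sigma F(f)\bigr\|_{q}\lsm\|f\|_{q_1}^2\bigl\||\nabla|^\sigma f\bigr\|_{q_2},\qquad\tfrac1q=\tfrac2{q_1}+\tfrac1{q_2},
\end{equation}
for $\sigma\geq0$ and $1<q,q_1,q_2<\infty$. We also use the radial Sobolev inequality
\begin{equation}\label{strauss}
|x|^{d-1}|f(x)|^2\lsm\|f\|_2\|\nabla f\|_2\qquad\text{for radial }f.
\end{equation}

\subsection{Strichartz estimates}
We use the standard Strichartz estimates, including the endpoint \cite{KT}, and the local smoothing estimate \cite{CS}
\begin{equation}\label{smoothing}
\int_\R\int_{|x|\leq R}|e^{it\Delta}P_Nf|^2\,dx\,dt\lsm\tfrac RN\|f\|_2^2.
\end{equation}
The following is the case $q=8$ of the weighted estimate from \cite{KTV,KVZ}, in the dual form recorded in \cite{KLVZ}.

\begin{lem}[Weighted Strichartz]\label{L:wes}
For any interval $J$ and any spherically symmetric $G:J\times\R^d\to\C$,
\[
\Bigl\|\int_Je^{-i\tau\Delta}G(\tau)\,d\tau\Bigr\|_2\lsm\bigl\||x|^{-\frac{d-1}4}G\bigr\|_{L^{8/7}_tL^{4/3}_x(J\times\R^d)}.
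\]
\end{lem}

Strichartz and Sobolev embedding give
\begin{equation}\label{X free}
\|e^{it\Delta}f\|_{\X(\R)}\lsm\|f\|_{\dot H^{s_c}_x}\quad\text{and}\quad\|e^{it\Delta}f\|_{L^\infty_t\dot H^{s_0,p}_x}\lsm\|f\|_{\dot H^{s_c+1/16}_x}.
\end{equation}
In the same way, solutions belong to $\X(J)$ for compact $J$. The next lemma follows the scheme of Kato \cite{Ka}.

\begin{lem}[Continuation]\label{L:continue}
There exists $\eta_0>0$ such that if $0\leq t_0<T_+$ and
\[
\|e^{i(t-t_0)\Delta}u(t_0)\|_{\X([t_0,T_+))}\leq\eta_0,
\]
then $T_+=\infty$ and $u$ scatters.
\end{lem}

\begin{proof}
We work on $J=[t_0,T]$ with $T<T_+$. We have $\dot H^{s_0,p}_x\subset L^{16d/15}_x$ and $\|e^{it\Delta}\|_{p'\to p}\lsm|t|^{-15/16}$. Hence the Hardy--Littlewood--Sobolev inequality and \eqref{leibniz} bound the Duhamel term in $\X$ by
\[
\bigl\||\nabla|^{s_0}F(u)\bigr\|_{L^{32/3}_tL^{p'}_x}\lsm\|u\|_{\X}^3.
\]
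A continuity argument in $T$ gives $\|u\|_{\X(J)}\leq2\eta_0$. The pair $(\frac{32}{15},p)$ is admissible, and by \eqref{leibniz},
\[
\bigl\||\nabla|^{s_c}F(u)\bigr\|_{L^{32/17}_tL^{p'}_x}\lsm\|u\|_\X^2\,\bigl\||\nabla|^{s_c}u\bigr\|_{L^{32/15}_tL^p_x}.
\]
For small $\eta_0$, Strichartz then yields $\|u\|_{\dot W(J)}\lsm\|u(t_0)\|_{\dot H^{s_c}_x}$, uniformly in $T$. Now apply Theorem~\ref{T:local}.
\end{proof}

\subsection{An in-out decomposition}
We need to propagate each piece both forward and backward in time. For this, a phase-space decomposition in the style of Enss \cite{En} is more convenient than the one in \cite{KLVZ}.

Let $\{\omega_j\}$ be a finite smooth partition of unity on the unit sphere, with $\omega_j$ supported within distance $\frac1{10}$ of a unit vector $e_j$. Extend each $\omega_j$ to be homogeneous of degree zero. Let $P_{N,k}$ be the multiplier with symbol $\chi(\xi/N)\omega_k(\xi)$. Call the pair $(j,k)$ \emph{outgoing} if $e_j\cdot e_k\geq0$ and \emph{incoming} otherwise. For $N\geq1$, define
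\[
\Pi_N^+f:=\sum_{\text{outgoing}}P_{N,k}(\omega_j\chi f),\qquad\Pi_N^-f:=\sum_{\text{incoming}}P_{N,k}(\omega_j\chi f).
\]
Then
\begin{equation}\label{Pi}
P_N(\chi f)=\Pi^+_Nf+\Pi^-_Nf\quad\text{and}\quad\sum_{N\geq1}N^{2\sigma}\|\Pi^\pm_Nf\|_2^2\lsm_\sigma\|\chi f\|_{H^\sigma}^2.
\end{equation}

\begin{lem}[Kernel estimates]\label{L:kernel}
There exists $c_0>0$ such that the following holds. Let $Q$ have symbol $q(\xi/N)$, where $N\geq1$ and $q$ is a fixed smooth function supported where $\frac12\leq|\xi|\leq2$ and $\bigl|\frac\xi{|\xi|}-e_k\bigr|\leq\frac15$. If $x\in\supp(\omega_j\chi)$, $\tau\geq0$, and $\frac{|y|}{1+N\tau}\notin(c_0,c_0^{-1})$, then
\[
\bigl|[Qe^{\mp i\tau\Delta}](x,y)\bigr|+\bigl|[Qe^{\pm i\tau\Delta}](y,x)\bigr|\lsm_{q,n}\bigl(N(1+N\tau)\bigr)^{-n}.
\]
The upper signs apply if $(j,k)$ is outgoing and the lower signs if it is incoming.
\end{lem}

\begin{proof}
Both kernels are integrals in $\xi$ whose phase has gradient $\pm(x\pm2\tau\xi-y)$, the inner sign being the one in the statement. On the support of the amplitude, $\pm x\cdot\xi\geq-\frac3{10}|x||\xi|$, and so $|x\pm2\tau\xi|\sim1+N\tau$. For small $c_0$, the gradient therefore has length $\gtrsim1+N\tau$. Rescale $\xi$ by $N$ and integrate by parts repeatedly.
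\end{proof}

As a first application, we show that outgoing waves contribute little to the norm of $\X$ in the future, even when they are rough.

\begin{lem}[Future evolution]\label{L:future}
Let $f$ be radial, $N\geq1$, and $q\in\{32,\infty\}$. Then
\[
\|e^{it\Delta}P_N(\chi f)\|_{L^q_t\dot H^{s_0,p}_x([0,\infty)\times\R^d)}\lsm N^{s_c+\frac1{16}}\|\Pi_N^-f\|_2+N^{-\frac1{12}}\|\chi f\|_{H^s}.
\]
\end{lem}

\begin{proof}
The function $g(t):=|\nabla|^{s_0}e^{it\Delta}P_N(\chi f)$ is radial and has frequency $\sim N$. Interpolating between $L^2_x$ and \eqref{strauss},
\[
\|g(t)\|_{L^p(|x|\geq c_0(1+Nt))}\lsm N^{\frac16}(1+Nt)^{-\frac12}\|g(t)\|_2\lsm N^{-\frac1{12}}(1+Nt)^{-\frac12}\|\chi f\|_{H^s}.
\]
In the region $|x|\leq c_0(1+Nt)$ we use the decomposition \eqref{Pi}. By Lemma~\ref{L:kernel}, the outgoing part is pointwise $O\bigl((N(1+Nt))^{-n}\|\chi f\|_2\bigr)$. The incoming part is controlled by \eqref{X free}.
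\end{proof}

\section{Regularity away from the origin}\label{S:reg}

In this section $u$ is a spherically symmetric solution on $I=[t_-,t_+]$, with $0\in I$, and
\[
u_\pm(t):=e^{i(t-t_\pm)\Delta}u(t_\pm).
\]
We will bound derivatives of $u$ in terms of $u_\pm$ and the local mass. To describe the available bounds on the mass, we introduce some weights. Let
\[
k(R):=\max\{1,R\}^\gamma\quad\text{and}\quad\T(R):=R^2/k(R).
\]
Fix $0<\eta\leq1$ and a dyadic $\rho>0$. For $z=(t,R)$ with $t\in I$, let $\bar R$ be the least dyadic number such that $\bar R\geq\max\{R,\rho\}$ and $\T(\bar R)\geq|t|$. Define
\begin{equation}\label{weights}
\alpha(z):=\eta\,\bar R^\kappa(\bar R/R)^d\quad\text{and}\quad K(z):=k(\bar R)(\bar R/R)^{16d}.
\end{equation}
Note that $K\geq1$ and, since $\gamma=16\kappa$,
\begin{equation}\label{alpha K}
\alpha^2\leq\eta^2K^{1/8}.
\end{equation}

\begin{prop}[Regularity]\label{P:reg}
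Suppose that $[u(t)]_{R,0}\leq\alpha(z)$ and $[u_\pm(t)]_{R,s}\leq\alpha(z)$ for all $z=(t,R)$. Then at every $z$,
\begin{equation}\label{reg1}
[u(t)]_{R,s}\lsm\alpha K^s\quad\text{and}\quad[u(t)]_{R,1}\lsm\alpha K.
\end{equation}
Moreover, there is $C=C(d)$ such that for all $N\geq1$,
\begin{equation}\label{reg2}
\bigl\|\Pi_N^\pm(u-u_\pm)^R(t)\bigr\|_2\lsm_n\bigl(1+\tfrac KN\bigr)^C\alpha\Bigl\{\eta^2\bigl(\tfrac KN\bigr)^{s+\frac78}+KN^{-n}\Bigr\}.
\end{equation}
The implicit constants are independent of $u$, $I$, $\eta$, and $\rho$.
\end{prop}

The first step is to follow outgoing waves to time $t_+$ and incoming waves to time $t_-$. Write
\[
\mathcal C(t,R):=\langle u(t)\rangle_{R,0}^{5/4}\,\langle u(t)\rangle_{R,1}^{3/4}\,\langle u(t)\rangle_{R,s}.
\]

\begin{lem}[Integration along rays]\label{L:ray}
For $t\in I$ and $N\geq1$,
\begin{align*}
\bigl\|\Pi_N^\pm(u-u_\pm)^R(t)\bigr\|_2\lsm_n\sum_{L\geq1}L^{s_c}\sup_{t'}\Bigl\{&(NL)^{-s-\frac78}\,\mathcal C(t',LR)\\
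&+(NL)^{-n}\langle(u-u_\pm)(t')\rangle_{LR,1}\Bigr\},
\end{align*}
where the supremum is over $t'\in I$ with $|t'-t|\leq2LR^2/N$.
\end{lem}

\begin{proof}
By scaling and translation we may take $R=1$ and $t=0$. We treat one outgoing pair $(j,k)$; for incoming pairs, integrate backward to $t_-$ instead. Let $v:=u-u_+$. Choose a smooth radial function $\theta$, compactly supported in $\R^d\setminus\{0\}$ and equal to one on $c_0\leq|y|\leq c_0^{-1}$. Put $\theta_\tau(y):=\theta(y/(1+N\tau))$. We may assume that $\theta=1$ on $\supp\chi$.

Take $Q$ as in Lemma~\ref{L:kernel}, with symbol equal to one within distance $\gtrsim N$ of the support of the symbol of $P_{N,k}$. As $\omega_j\chi$ has a rapidly decaying Fourier transform, $P_{N,k}\,\omega_j\chi\,(1-Q)$ has norm $O(N^{-n})$ on $L^2_x$. Thus
\[
\|P_{N,k}(\omega_j\chi v(0))\|_2\lsm\|\omega_j\chi\,Q(\theta v(0))\|_2+N^{-n}\|\theta v(0)\|_2.
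\]
The last term is acceptable. Since $v(t_+)=0$, the Duhamel formula gives
\begin{gather*}
\theta v(0)=i\int_0^{t_+}e^{-i\tau\Delta}\bigl(\theta_\tau F(u)+G\bigr)(\tau)\,d\tau,\\
G:=(i\partial_\tau\theta_\tau+\Delta\theta_\tau)v+2\nabla\theta_\tau\cdot\nabla v.
\end{gather*}
We split the integral into the intervals $J_L$ on which $L\leq1+N\tau<2L$. These have length at most $L/N$.

On $J_L$, the function $G$ is supported where $|y|\sim L$ and where Lemma~\ref{L:kernel} applies. Also, $\|G(\tau)\|_1\lsm NL^d\langle v(\tau)\rangle_{L,1}$. Its contribution is therefore bounded by $(NL)^{-n}\sup\langle v\rangle_{L,1}$ for every $n$.

For the nonlinear term, use $Q=Q\tilde P_N$, discard the bounded operator $\omega_j\chi Q$, and rescale by $L$. This produces a factor $L^{s_c}$, changes the frequency to $NL$, and shortens the time interval to length at most $(NL)^{-1}$. At each time, the rescaled source is a smooth radial multiple $h$ of $F(g)$. Here $g$ is $u^L$ cut off to a fixed annulus, so that $\|g\|_{H^\sigma}\lsm\langle u\rangle_{L,\sigma}$. We have
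\[
\bigl\||x|^{-\frac{d-1}4}\tilde P_{NL}h\bigr\|_{4/3}\lsm(NL)^{-s}\|h\|_{H^{s,4/3}}.
\]
Indeed, away from the origin the weight is bounded. Near the origin it belongs to $L^{4/3}_x$, and there $|\tilde P_{NL}h|\lsm(NL)^{-n}\|h\|_1$. By \eqref{leibniz} and \eqref{strauss},
\[
\|h\|_{H^{s,4/3}}\lsm\|g\|_8^2\|g\|_{H^s}\lsm\|g\|_2^{5/4}\|g\|_{H^1}^{3/4}\|g\|_{H^s}\lsm\mathcal C(\tau,L).
\]
Lemma~\ref{L:wes} and H\"older's inequality in time now bound the contribution of $J_L$ by $L^{s_c}(NL)^{-s-7/8}\sup\mathcal C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:reg}]
We first compare the weights along a ray. Let $z=(t,R)$, $N\geq1$, and $\lambda:=1+K(z)/N$. Let $z'=(t',R')$ with $R'\sim LR$, $L\geq1$, and $|t'-t|\leq2LR^2/N$. Put $R_1:=\max\{\bar R,LR\}$. Because $R/k(R)$ increases with $R$,
\[
\frac{LR^2}N\leq R_1\,\frac{\bar R}{k(\bar R)}\,\frac{k(\bar R)}N\leq\lambda\T(R_1).
\]
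Hence $|t'|\leq3\lambda\T(R_1)$, and so $\bar R'\lsm\lambda R_1$. It follows that $\bar R'\lsm\lambda L\bar R$ and $\bar R'/R'\lsm\lambda\bar R/R$. Consequently,
\begin{equation}\label{compare}
\alpha(z')\lsm\lambda^{d+1}L^\kappa\alpha(z)\quad\text{and}\quad K(z')\lsm\lambda^{16d+1}L^\gamma K(z).
\end{equation}

Next, let
\[
\Theta:=1+\sup_z\frac{[u(t)]_{R,s}}{\alpha(z)K(z)^s}.
\]
This is finite, since $u\in C^0_t\dot H^{s_c}_x(I\times\R^d)$ and $\alpha\geq\eta\rho^\kappa$. By interpolation, $[u(t)]_{R,1}\lsm\Theta^{1/s}\alpha K$. Thus by \eqref{compare}, at the points appearing in Lemma~\ref{L:ray},
\[
\mathcal C(t',LR)\lsm\lambda^CL^{3\kappa+\gamma(s+\frac34)}\,\Theta^{1+\frac3{4s}}\,\alpha^3K^{s+\frac34},
\]
with $\alpha$ and $K$ evaluated at $z$. The sum over $L$ converges, because $s_c-s-\frac78=-\frac14$ and $3\kappa+\gamma(s+\frac34)<\frac18$. Using \eqref{alpha K}, we obtain
\begin{equation}\label{reg3}
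\bigl\|\Pi_N^\pm(u-u_\pm)^R(t)\bigr\|_2\lsm_n\lambda^C\alpha\Bigl\{\eta^2\Theta^{1+\frac3{4s}}\bigl(\tfrac KN\bigr)^{s+\frac78}+\Theta KN^{-n}\Bigr\}.
\end{equation}

To bound $\Theta$, we use the identity
\begin{equation}\label{split}
P_N(\chi u^R)=\sum_\pm\Pi_N^\pm u_\pm^R+\sum_\pm\Pi_N^\pm(u-u_\pm)^R
\end{equation}
at frequencies $N>\Lambda K$, where $\Lambda\geq1$. For these, $\lambda\leq2$. At lower frequencies we use $[u(t)]_{R,0}\leq\alpha$. By \eqref{Pi} and \eqref{reg3}, this yields
\[
\Theta\lsm\Lambda^s+\Lambda^{-\frac78}\Theta^{1+\frac3{4s}}+\Lambda^{-1}\Theta.
\]
With $\Lambda=\Theta^{13/(14s)}$, each term on the right is a power of $\Theta$ with exponent less than one. Hence $\Theta\lsm1$, which proves \eqref{reg1} and turns \eqref{reg3} into \eqref{reg2}.
\end{proof}

\section{A truncated virial inequality}\label{S:virial}

The goal of this section is the following estimate. Its first hypothesis permits an arbitrary polynomial singularity at the origin.

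\begin{prop}[Control of the interior]\label{P:interior}
Let $u$ be a spherically symmetric solution on $[-2,2]$, let $b\geq0$, and let $0<\alpha\leq1$. Suppose that
\[
\sup_{|t|\leq2}[u(t)]_{R,1}\lsm\alpha R^{-b}\ \ \text{for all }R\leq2,\qquad\int_{-2}^2[u(t)]_{1,2}^2+[u(t)]_{2,2}^2\,dt\lsm\alpha^2.
\]
Then
\[
\sup_{|t|\leq1}\int_{|x|\leq1}|x|^{\frac{d-4}3}|u(t,x)|^2\,dx\lsm_b\alpha^2\quad\text{and}\quad\int_{-1}^1\int_{|x|\leq1}|u|^3\,dx\,dt\lsm_b\alpha^{\frac32}.
\]
\end{prop}

We write $r=|x|$ and $y=\log r$, and set
\begin{gather*}
\beta:=\tfrac{d-1}3,\qquad\delta:=4\beta-6>0,\qquad\psi:=r^{2\beta-2}u,\qquad\zeta:=-ir^{2\beta}u_t,\\
W:=r^2|u|^2=r^{-\delta}|\psi|^2,\qquad j:=\Im(\bar\psi\psi_y).
\end{gather*}
In these variables, \eqref{nls} reads
\begin{equation}\label{psi eq}
\zeta=\psi_{yy}+(3-\beta)\psi_y-2(\beta^2-1)\psi+W\psi.
\end{equation}
We will control the densities
\[
\ee:=|\psi|^2+|\psi_y|^2+W|\psi|^2\quad\text{and}\quad\dd:=\ee+|\zeta|^2+r^{-\delta}j^2.
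\]

\begin{lem}[Monotonicity formula]\label{L:mono}
There is a density $\mm$, with $|\mm|\lsm r^2\sqrt{\dd\ee}$, such that for every nonnegative $h\in C_c^\infty(\R)$,
\[
\frac d{dt}\int h\,\mm\,dy\geq c\int h\,\dd\,dy-C\int\bigl(|h_y|+|h_{yy}|\bigr)(1+W)\,\dd\,dy
\]
in the sense of distributions in $t$. The constants $c,C>0$ depend only on $d$.
\end{lem}

\begin{proof}
The proof has three steps.

\smallskip
\noindent\emph{Step 1: Two local identities.}
Let $\phi:=r^\beta u$. Let a prime denote $r^\beta\partial_r$, and let $d\nu:=r^{-\beta}dr$, so that $g'\,d\nu=g_y\,dy$. Since $d-1=3\beta$, equation \eqref{nls} becomes
\begin{equation}\label{phi eq}
m\tau=\phi''-V\phi+f,
\end{equation}
where
\[
\tau:=-i\phi_t,\quad m:=r^{2\beta},\quad V:=\beta(2\beta-1)r^{2\beta-2},\quad\varrho:=|\phi|^2,\quad f:=\varrho\phi.
\]
Define
\[
\Gamma:=\Re(\bar\phi'\phi_t),\qquad B:=\Im(\bar\phi'\phi_t),\qquad\Omega:=\Im(\bar\phi\phi_t),\qquad J:=\Im(\bar\phi\phi').
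\]
For the moment, regard \eqref{phi eq} as a linear equation with source $f$, and assume that everything is smooth in $t$. Then $m\phi_{tt}=i(\phi_t''-V\phi_t+f_t)$. With $S:=\Im(\bar\phi'\phi_t')$, this gives
\[
m\Gamma_t=\tfrac m2(|\tau|^2)'-S'+\Im(\bar\phi''\phi_t')+VB-\Im(\bar\phi'f_t).
\]
Substituting for $\phi''$ from \eqref{phi eq}, we find
\begin{align*}
\Im(\bar\phi''\phi_t')&=\tfrac m2(|\tau|^2)'+V(\Omega'-B)-\Im(\bar f\phi_t)'+\Im(\bar f'\phi_t),\\
S&=B'-m|\tau|^2-V\Omega+\Im(\bar f\phi_t).
\end{align*}
Therefore
\begin{equation}\label{linear id}
\begin{aligned}
m\Gamma_t={}&\bigl[2m|\tau|^2+2V\Omega-B'-2\Im(\bar f\phi_t)\bigr]'\\
&-m'|\tau|^2-V'\Omega+\Im(\bar f'\phi_t-\bar\phi'f_t).
\end{aligned}
\end{equation}

As $s_c\geq2$, on $r>0$ we have $\phi\in L^\infty_tH^2_{\mathrm{loc}}$ and $\phi_t\in L^\infty_tL^2_{\mathrm{loc}}$. Thus $\phi$ and $f$ are locally bounded and locally $H^1$ in $(t,r)$. Every term in \eqref{linear id} is a derivative of a quadratic expression in $\phi$, $f$, and their first derivatives. So mollifying in time shows that \eqref{linear id} holds for our solution, in the sense of distributions. The identities
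\begin{equation}\label{J id}
J_t=\Omega'-2B\quad\text{and}\quad(\varrho J)_t=(\varrho\Omega)'-2\varrho'\Omega+2\varrho_tJ
\end{equation}
hold for every smooth function $\phi$, and hence, by approximation, for ours.

For $f=\varrho\phi$ we have $\Im(\bar f\phi_t)=\varrho\Omega$ and $\Im(\bar f'\phi_t-\bar\phi'f_t)=\varrho'\Omega+\varrho_tJ$. Also, $m\varrho_t=-2J'$ by \eqref{phi eq}, so that $2\varrho_tJ=-\frac2m(J^2)'$. Adding half of the second identity in \eqref{J id} to \eqref{linear id}, we arrive at
\begin{equation}\label{third}
\partial_t\bigl(m\Gamma+\tfrac12\varrho J\bigr)=\mathcal H'-m'|\tau|^2-V'\Omega-\tfrac{2m'}{m^2}J^2,
\end{equation}
where $\mathcal H:=2m|\tau|^2+2V\Omega-\frac32\varrho\Omega-\frac2mJ^2-B'$.

\smallskip
\noindent\emph{Step 2: The density.}
Define $\mm$ by
\[
\mm\,dy:=-\bigl[m\Gamma+\tfrac12\varrho J+2\beta(\beta-2)r^{2\beta-2}J\bigr]\,d\nu.
\]
Let $X:=\Re(\bar\psi\zeta)$ and $Z:=\Re(\bar\psi_y\zeta)$. Then $d\nu=r^{1-\beta}dy$ and
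\begin{gather*}
\phi=r^{2-\beta}\psi,\qquad\phi'=r\bigl(\psi_y+(2-\beta)\psi\bigr),\qquad\tau=r^{-\beta}\zeta,\\
\Omega=r^{2-2\beta}X,\qquad B=r^{1-\beta}\bigl(Z+(2-\beta)X\bigr),\qquad J=r^{3-\beta}j.
\end{gather*}
Hence
\[
|\mm|\lsm r^2\bigl(|\zeta|(|\psi|+|\psi_y|)+r^{-\delta}|\psi|^2|j|+|j|\bigr)\lsm r^2\sqrt{\dd\ee}.
\]
The same formulas and \eqref{J id} give
\begin{align*}
\bigl[m'|\tau|^2+V'\Omega+\tfrac{2m'}{m^2}J^2\bigr]d\nu&=2\beta\bigl[|\zeta|^2+(2\beta-1)(\beta-1)X+2r^{-\delta}j^2\bigr]dy,\\
-r^{2\beta-2}J_t\,d\nu&=\bigl[2(X+Z)-X_y\bigr]dy.
\end{align*}
Combining these with \eqref{third}, we obtain
\begin{equation}\label{m eq}
\mm_t=2\beta\bigl(\qq+2r^{-\delta}j^2\bigr)-\partial_y\bigl[\mathcal H+2\beta(\beta-2)X\bigr],
\end{equation}
where
\begin{gather*}
\qq:=|\zeta|^2+(2\beta-3)(\beta+1)X+(2\beta-4)Z,\\
\mathcal H=2|\zeta|^2+\bigl(2\beta(2\beta-1)-\tfrac32W\bigr)X-2r^{-\delta}j^2-(\partial_y+1-\beta)\bigl(Z+(2-\beta)X\bigr).
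\end{gather*}
When \eqref{m eq} is tested against $h$, the total derivative contributes only errors of the form allowed in the lemma.

\smallskip
\noindent\emph{Step 3: Positivity.}
Write $\equiv$ for equality up to the $y$-derivative of an expression that is $O(\ee)$. Such terms also produce allowable errors. By \eqref{psi eq},
\begin{align}
X&\equiv-|\psi_y|^2-2(\beta^2-1)|\psi|^2+W|\psi|^2,\label{X id}\\
Z&\equiv(3-\beta)|\psi_y|^2+(\beta-\tfrac32)W|\psi|^2.\notag
\end{align}
Eliminating the quartic term,
\[
2Z-(2\beta-3)X\equiv3|\psi_y|^2+2(2\beta-3)(\beta^2-1)|\psi|^2.
\]
Put $a:=\beta(2\beta-3)$. Then $\qq=|\zeta|^2-2Z+2aX+(\beta-1)[2Z-(2\beta-3)X]$. Since $\Re(\bar\psi\psi_y)\equiv0$, completing the square gives
\begin{equation}\label{square}
\qq\equiv|\zeta-\psi_y+a\psi|^2+(3\beta-4)|\psi_y|^2+(2\beta-3)(\beta^2-2\beta+2)|\psi|^2.
\end{equation}
For $d\geq6$ we have $\beta\geq\frac53$, so the right-hand side is $\gtrsim|\zeta|^2+|\psi_y|^2+|\psi|^2$. The term $W|\psi|^2$ in $\dd$ is then controlled through \eqref{X id}, and the term $r^{-\delta}j^2$ appears in \eqref{m eq} with a positive coefficient.
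\end{proof}

\begin{rem}\label{R:five}
When $d=5$, the last coefficient in \eqref{square} is negative. This is unavoidable for such a formula. The equation has smooth static solutions that decay like $1/r$. For $d=5$ they have $0<\int\dd\,dy<\infty$, whereas for $d\geq6$ this integral diverges at infinity.
\end{rem}

\begin{proof}[Proof of Proposition~\ref{P:interior}]
By \eqref{strauss} and \eqref{psi eq}, on the annulus $R\leq r\leq2R$ we have $W\lsm\langle u\rangle_{R,1}^2$ and
\[
\int\dd\,dy\lsm R^\delta\bigl(1+\langle u\rangle_{R,1}\bigr)^4\langle u\rangle_{R,2}^2.
\]
As $u\in L^\infty_t\dot H^{s_c}_x$, this is $O_u(R^\delta)$. Because $\delta>0$, we may apply Lemma~\ref{L:mono} with $h=\varphi(r)-\varphi(r/R)$ and let $R\to0$. The remaining error is supported in $\frac54\leq r\leq\frac32$, where $W\lsm1$. Thus
\[
\frac d{dt}\int\varphi\,\mm\,dy\geq c\int\varphi\,\dd\,dy-C\bigl([u]_{1,2}^2+[u]_{2,2}^2\bigr),
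\]
and the integrals on both sides are bounded in time.

Test this inequality against $\theta(t)^\ell$, where $\theta(t):=\varphi(|t|)$ and $\ell\geq2b+3$ is an integer. By Young's inequality,
\[
|\partial_t(\theta^\ell)\,\mm|\leq\tfrac c4\theta^\ell\dd+C_\ell\,\theta^{\ell-2}r^4\ee\leq\tfrac c2\theta^\ell\dd+C_\ell'\,r^{2\ell}\ee.
\]
The first term on the right is absorbed. For the second, the hypothesis gives
\[
\int\varphi\,r^{2\ell}\ee\,dy\lsm\sum_{R\leq2}R^{2\ell+\delta}\bigl(\alpha^2R^{-2b}+\alpha^4R^{-4b}\bigr)\lsm_b\alpha^2.
\]
Hence $\int_{-1}^1\int_{r\leq1}\dd\,dy\,dt\lsm_b\alpha^2$. In the original variables, this implies
\[
\int_{-1}^1\int_{|x|\leq1}|x|^{\frac{d-4}3}\Bigl(|u_t|^2+|u|^2+\frac{|u|^4}{|x|^2}\Bigr)\,dx\,dt\lsm_b\alpha^2.
\]
The first claim follows by Sobolev embedding in time. The second follows from H\"older's inequality, since $|x|^{10-d}$ is locally integrable.
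\end{proof}

\section{Proof of Theorem~\ref{T:two}}\label{S:two}

By scaling, we may take the length $R$ in the statement to be one; the letter $R$ is then free for other uses. Thus $I=[t_-,t_+]$ has length at least one, and the free waves $u_\pm$ satisfy
\[
c_N^\pm:=\|P_Nu_\pm\|_{\dot H^{s_c}_x}\leq\eps\max\{N,N^{-1}\}^\kappa.
\]
It suffices to treat small $\eta$. We begin by choosing $t_*$.

\begin{lem}[The free waves]\label{L:free}
There exists $t_*\in[t_+-\frac23,t_+-\frac13]$ such that, after translating time so that $t_*=0$,
\begin{align}
[u_\pm(t)]_{R,s}&\lsm\eps\max\{R,R^{-1}\}^\kappa&&\text{for all $t$ and $R$},\label{F0}\\
[u_\pm(t)]_{R,s}&\lsm\eps\bar R^\kappa(\bar R/R)^d&&\text{whenever $R\leq\bar R$ and $|t|\leq\T(\bar R)$},\label{F1}\\
\int_{|t|\leq2R^2}[u_\pm(t)]_{R,s+1}^2\,dt&\lsm\eps^2R^{2+2\kappa}&&\text{for $R\leq1$}.\label{F2}
\end{align}
\end{lem}

\begin{proof}
Note that $s+1=s_c+\frac38$. If $NR\geq1$, then \eqref{smoothing} gives
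\[
\bigl\|[P_Nu_\pm]_{R,s+1}\bigr\|_{L^2_t(\R)}\lsm R(NR)^{-\frac18}c_N^\pm.
\]
If $NR\leq1$, then Bernstein's inequality and the endpoint Strichartz estimate give
\[
\bigl\|[P_Nu_\pm]_{R,s+1}\bigr\|_{L^\infty_t(\R)}\lsm NR\,c_N^\pm\quad\text{and}\quad\bigl\|[P_Nu_\pm]_{R,s+1}\bigr\|_{L^2_t(\R)}\lsm R\,c_N^\pm.
\]
Let $Y(t,R):=\sum_\pm\langle u_\pm(t)\rangle_{R,s+1}$. Summing in $N$, we find that for any interval $J$,
\begin{align}
\|Y(\cdot,R)\|_{L^2(J)}&\lsm\eps R\max\{R,R^{-1}\}^\kappa&&\text{if }|J|\lsm R^2,\label{Y1}\\
\|Y(\cdot,R)\|_{L^2(J)}&\lsm\eps R^{1-\kappa}&&\text{if $|J|\lsm1$ and $R\leq1$}.\label{Y2}
\end{align}
For \eqref{Y2}, we used the $L^\infty_t$ bound when $N\leq1$ and the $L^2_t$ bounds when $N>1$.

A free solution $v$ obeys $\bigl|\frac d{dt}\|\chi v\|_{H^s}^2\bigr|\lsm\|\chi v\|_{H^{s+1}}\|\chi\Delta v\|_{H^{s-1}}$. After rescaling, this yields
\begin{equation}\label{trace}
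[u_\pm(t)]_{R,s}^2\lsm R^{-2}\int_{|t'-t|\leq R^2}Y(t',R)^2\,dt'.
\end{equation}
Together with \eqref{Y1}, this proves \eqref{F0}, and hence \eqref{F1} when $\bar R\geq1$.

By \eqref{Y2}, the function $\sum_{R\leq1}R^{-1}Y(t,R)^2$ has integral $O(\eps^2)$ over $[t_+-3,t_++3]$. The Hardy--Littlewood maximal inequality provides a time $t_*$ in the required interval such that
\[
\int_{|t-t_*|\leq\tau}Y(t,R)^2\,dt\lsm\eps^2R\tau\quad\text{for all $R\leq1$ and $0<\tau\leq2$}.
\]
This gives \eqref{F2}. For $\bar R\leq1$, take $\tau=2\bar R^2$ and use \eqref{trace} to get $[u_\pm(t)]_{R,s}^2\lsm\eps^2\bar R^2/R$. This implies \eqref{F1}.
\end{proof}

From now on $t_*=0$, so that $[-\frac13,\frac13]\subset I$ and $t_+\leq1$. Define
\[
\A(L):=\sup\bigl\{(R/L)^d\,[u(t)]_{R,0}:\ R\leq L,\ t\in I,\ |t|\leq\T(L)\bigr\}.
\]
Then
\begin{equation}\label{A mono}
\A(L')\leq(L/L')^d\A(L)\quad\text{for }L'\leq L.
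\end{equation}
Our induction hypothesis is
\[
H(\eta,\rho):\qquad\A(L)\leq\eta L^\kappa\quad\text{for all }L\geq\rho.
\]
It implies $[u(t)]_{R,0}\leq\alpha(z)$, with $\alpha$ as in \eqref{weights}.

Call $\eta\in(0,1]$ \emph{admissible} if $C\eps\leq\eta^3$, where $C\geq1$ is the constant in \eqref{F1}. In that case,
\begin{equation}\label{admissible}
[u_\pm(t)]_{R,s}\leq\eta^2\alpha(z)\quad\text{for all }z.
\end{equation}
So Proposition~\ref{P:reg} applies whenever $\eta$ is admissible and $H(\eta,\rho)$ holds. We write $\alpha_0:=\eta\rho^\kappa$. By \eqref{A mono}, to pass from $H(\eta,\rho)$ to $H(\eta,\rho/2)$ it suffices to show that
\begin{equation}\label{goal}
\A(\rho)\leq2^{-d-1}\alpha_0.
\end{equation}
We do this separately for large and small $\rho$.

\begin{lem}[Large scales]\label{L:large}
There exist $\eta_1>0$ and $\rho_1\geq1$, depending only on $d$, such that $H(\eta,\rho)$ implies $H(\eta,\rho/2)$ whenever $\eta\leq\eta_1$ is admissible and $\rho\geq\rho_1$.
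\end{lem}

\begin{proof}
Let
\[
\mu(t):=\rho^{2-d}\int\varphi\bigl(\tfrac x{2\rho}\bigr)|u(t,x)|^2\,dx.
\]
Then $\A(\rho)^2\lsm\sup\mu(t)$, the supremum being over $t\in I$ with $|t|\leq\T(\rho)$. This set of times contains $t_+$. Since $u(t_+)=u_+(t_+)$, \eqref{F0} gives $\mu(t_+)\lsm\eps^2\rho^{2\kappa}\leq\eta^4\alpha_0^2$. By local conservation of mass,
\begin{equation}\label{flux}
|\mu'(t)|\lsm\rho^{-2}\sum_{R,R'\in\{2\rho,4\rho\}}[u(t)]_{R,0}\,[u(t)]_{R',1}.
\end{equation}
At the points involved, $\alpha\sim\alpha_0$ and $K\sim\rho^\gamma$. Thus \eqref{reg1} alone only shows that $\mu$ changes by $O(\alpha_0^2)$, and we need to gain a small factor.

Let $1\leq\Lambda\leq K$. We bound frequencies $N\leq K/\Lambda$ by the $L^2_x$ norm. For higher frequencies we use \eqref{split}, \eqref{admissible}, and \eqref{reg2}. This gives
\[
[u(t)]_{R',1}\lsm\alpha_0\rho^\gamma\bigl\{\Lambda^{-1}+\Lambda^{C'}(\eta^2+\rho^{-\gamma})\bigr\}
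\]
for some $C'=C'(d)$. Integrating \eqref{flux} over a time interval of length at most $2\rho^{2-\gamma}$, we get
\[
\A(\rho)^2\lsm\alpha_0^2\bigl\{\Lambda^{-1}+\Lambda^{C'}(\eta^2+\rho^{-\gamma})\bigr\}.
\]
To obtain \eqref{goal}, choose $\Lambda$ large, and then $\eta_1$ small and $\rho_1$ large.
\end{proof}

\begin{lem}[Small scales]\label{L:small}
There exist $\eta_2>0$ and $\rho_2\leq1$, depending only on $d$, such that $H(\eta,\rho)$ implies $H(\eta,\rho/2)$ whenever $\eta\leq\eta_2$ is admissible and $\rho\leq\rho_2$.
\end{lem}

\begin{proof}
We work with the solution $v(t,x):=\rho u(\rho^2t,\rho x)$. We must prove that
\begin{equation}\label{goal v}
R^d[v(t)]_{R,0}\leq2^{-d-1}\alpha_0\quad\text{for $R\leq1$ and $|t|\leq1$}.
\end{equation}

\noindent\emph{Step 1: Bounds in the interior.}
Let $L\geq2$ satisfy $4L\rho\leq1$, and put $\alpha_L:=\alpha_0L^\kappa\leq\eta$. Then $v$ is defined for $|t|\leq2L^2$. At these times, \eqref{reg1} gives
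\begin{equation}\label{v H1}
[v(t)]_{R,1}\lsm\alpha_L(L/R)^{17d}\quad\text{for }R\leq2L.
\end{equation}
For $\frac L2\leq R\leq2L$, the weights at the corresponding points satisfy $K\sim1$ and $\alpha\sim\alpha_L$. So \eqref{split}, \eqref{admissible}, and \eqref{reg2} yield
\begin{equation}\label{v smooth}
\|P_N(\chi v^R(t))\|_2\lsm_n\alpha_L\bigl(\eta^2N^{-s}+N^{-n}\bigr)\quad\text{for all }N\geq1.
\end{equation}
We may instead estimate the free waves in \eqref{split} by \eqref{Pi} and \eqref{F2}. As $s+\frac78>2$, this gives
\[
L^{-2}\int_{|t|\leq2L^2}[v(t)]_{L,2}^2+[v(t)]_{2L,2}^2\,dt\lsm\alpha_L^2.
\]
Thus Proposition~\ref{P:interior} applies to $Lv(L^2t,Lx)$, with $b=17d$. By Cauchy--Schwarz, we deduce
\begin{equation}\label{v L1}
\sup_{|t|\leq L^2}\int_{|x|\leq L}|v|\,dx\lsm L^{d-1}\alpha_L,\qquad\int_{-L^2}^{L^2}\int_{|x|\leq L}|F(v)|\,dx\,dt\lsm L^{d-1}\alpha_L^{3/2}.
\end{equation}
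The case $L=2$ of the same proposition shows that for $R\leq1$ and $|t|\leq1$,
\[
R^d[v(t)]_{R,0}\lsm R^{d-s_c-\frac{d-4}6}\alpha_0\leq R\,\alpha_0.
\]
Hence \eqref{goal v} holds for $R\leq R_0$, where $R_0>0$ depends only on $d$.

\smallskip
\noindent\emph{Step 2: Low frequencies.}
Now let $L\geq8$ and $M\geq1$ be large, and set $\vartheta(x):=\varphi(2x/L)$. For $|t|\leq1$,
\[
\vartheta v(t)=e^{i(t+L^2)\Delta}\bigl(\vartheta v(-L^2)\bigr)-i\int_{-L^2}^te^{i(t-\tau)\Delta}\bigl(\vartheta F(v)+G\bigr)(\tau)\,d\tau,
\]
where $G:=[\Delta,\vartheta]v$. We apply $P_{\leq M}$ and estimate each term in $L^\infty_x$. By the dispersive estimate and \eqref{v L1}, the first term contributes $O(L^{-1}\alpha_L)$. By Bernstein and \eqref{v L1}, the nonlinearity contributes $O(M^dL^{d-1}\alpha_L^{3/2})$.

For the commutator, write $G(x)=L^{-3}g(x/L)$. The function $g=[\Delta,\varphi(2\,\cdot)]v^L$ involves only the pieces $\chi v^R$ with $R\in\{\frac L2,L\}$, and at most one derivative of them. Split these pieces at a frequency $N_0\sim\eta^{-2/d}$. By \eqref{v smooth}, the low parts are $O(\alpha_L)$ in $H^d$, and the high parts are $O(N_0^{-3/8}\alpha_L)$ in $H^1$. Thus $g=g_1+g_2$, with
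\[
\|g_1\|_{H^{d-1}}\lsm\alpha_L\quad\text{and}\quad\|g_2\|_2\lsm\eta^{\frac3{4d}}\alpha_L.
\]
Consequently,
\[
\|e^{i(t-\tau)\Delta}P_{\leq M}G\|_\infty\lsm L^{-3}\|\hat g\|_{L^1(|\xi|\leq2ML)}\lsm L^{-3}\alpha_L\bigl(1+(ML)^{\frac d2}\eta^{\frac3{4d}}\bigr).
\]
Integrating in $\tau$ and collecting terms, we obtain
\begin{equation}\label{v low}
\|P_{\leq M}(\vartheta v(t))\|_\infty\lsm\alpha_0\bigl(L^{-\frac12}+C_{L,M}\,\eta^{\frac3{4d}}\bigr).
\end{equation}

\smallskip
\noindent\emph{Step 3: High frequencies.}
Let $R_0\leq R\leq1$ and $|t|\leq1$. Put $\tilde\chi(x):=\varphi(x/2R)-\varphi(4x/R)$, and split $\vartheta v=\tilde\chi v+(\vartheta-\tilde\chi)v$. By \eqref{v H1} with $L=2$,
\[
\|P_{>M}(\tilde\chi v)\|_2\lsm M^{-1}\alpha_0.
\]
The second piece is supported at distance at least $R/4$ from $\supp\chi(\cdot/R)$. The decay of the kernel of $P_{\leq M}$ and \eqref{v L1} then give
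\[
\bigl\|\chi(\cdot/R)P_{>M}\bigl((\vartheta-\tilde\chi)v\bigr)\bigr\|_2\lsm_LM^{-1}\alpha_0.
\]
Combining these two bounds with \eqref{v low},
\[
[v(t)]_{R,0}\lsm\alpha_0\bigl(L^{-\frac12}+C_LM^{-1}+C_{L,M}\,\eta^{\frac3{4d}}\bigr).
\]
Choose $L$ large, then $M$ large, then $\eta_2$ small, and set $\rho_2:=1/(4L)$. This proves \eqref{goal v}.
\end{proof}

We can now complete the proof of Theorem~\ref{T:two}. Let $\eta\leq\min\{\eta_1,\eta_2\}$ and $\eta':=\eta(\rho_2/\rho_1)^{d+\kappa}$. Choose $\eps$ so small that $\eta'$, and hence also $\eta$, is admissible.

Since $u\in L^\infty_t\dot H^{s_c}_x(I\times\R^d)$, the function $\A$ is bounded. So $H(\eta',\rho)$ holds for all sufficiently large $\rho$, depending on $u$. Lemma~\ref{L:large} gives $H(\eta',\rho_1)$, and then \eqref{A mono} gives $H(\eta,\rho_2)$. By Lemma~\ref{L:small}, $H(\eta,\rho)$ holds for every $\rho>0$.

We apply Proposition~\ref{P:reg} at $z=(0,R)$, with $\rho\leq R$. Here $\alpha=\eta R^\kappa$ and $K=k(R)$. For $f=u(0)-u_-(0)$, we obtain
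\[
[f]_{R,0}\lsm\alpha,\qquad[f]_{R,s}\lsm\alpha K^s,\qquad\|\Pi_N^-f^R\|_2\lsm\alpha K^{s+1}N^{-s_c-\frac14}\quad\text{for }N\geq K.
\]
Let $\|\cdot\|_*$ denote the sum of the norms of $\X([0,\infty))$ and $L^\infty_t\dot H^{s_0,p}_x([0,\infty)\times\R^d)$. By Lemma~\ref{L:future},
\begin{equation}\label{piece N}
\|e^{it\Delta}P_N(\chi f^R)\|_*\lsm\alpha K^{s+1}N^{-\frac1{12}}\quad\text{for }N\geq K.
\end{equation}
By \eqref{X free}, the frequencies below $K$ contribute at most $K^{s_c+1/16}\alpha\leq K^{s+1}\alpha$. Therefore
\begin{equation}\label{piece R}
\|e^{it\Delta}(\chi f^R)\|_*\lsm\alpha K^{s+1}\leq\eta R^\kappa\max\{1,R\}^{\frac1{20}}.
\end{equation}

Finally, write $f=\sum_R\chi(\cdot/R)f$ and undo the scaling. The norm of $\X$ is scale invariant, while the norm of $\dot H^{s_0,p}_x$ acquires a factor $R^{-1/16}$. Using \eqref{piece R}, with the $\X$ bound for $R\leq1$ and the $L^\infty_t$ bound for $R>1$, we get
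\[
\|e^{it\Delta}f\|_{\X([0,1])}\lsm\eta\sum_{R\leq1}R^\kappa+\eta\sum_{R>1}R^{\kappa+\frac1{20}-\frac1{16}}\lsm\eta.
\]
The operator $P_{>1}$ is bounded on $\X$. For $R>1$, it retains only those frequencies $N$ of $\chi f^R$ with $N>R\geq K$. Thus \eqref{piece N} and \eqref{piece R} give
\[
\|e^{it\Delta}P_{>1}f\|_{\X([0,\infty))}\lsm\eta\sum_{R\leq1}R^\kappa+\eta\sum_{R>1}R^{\kappa+\frac1{20}-\frac1{12}}\lsm\eta.
\]
This completes the proof of Theorem~\ref{T:two}.\qed

\section{Proof of Theorems~\ref{T:main} and~\ref{T:global}}\label{S:end}

Fix $\eta$ so small that the conclusion of Theorem~\ref{T:two} holds with right-hand side $\eta_0/3$, where $\eta_0$ is as in Lemma~\ref{L:continue}. Let $\eps=\eps(d)$ be the corresponding constant. By \eqref{envelope} and Young's inequality for sequences,
\begin{equation}\label{square sum}
\sum_Rc_R(g)^2\lsm\|g\|_{\dot H^{s_c}_x}^2.
\end{equation}
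In particular, $c_R(u_0)\to0$ both as $R\to0$ and as $R\to\infty$.

\begin{proof}[Proof of Theorem~\ref{T:main}]
Write $T=T_+<\infty$. Choose $R_0$ so small that $R_0^2\leq T/2$, that $c_R(u_0)\leq\eps$ for all $R\leq R_0$, and that
\[
\|e^{it\Delta}u_0\|_{\X([T-R_0^2,T])}\leq\eta_0/3.
\]
We claim that
\begin{equation}\label{every scale}
c_R(u(t))>\eps\quad\text{whenever}\quad0<3(T-t)\leq R^2\leq R_0^2.
\end{equation}

Suppose this fails for some $t$ and $R$, and apply Theorem~\ref{T:two} on $[0,t]$. The resulting time $t_*$ satisfies $T-R^2\leq t_*<T$. Since $u(t_*)=e^{it_*\Delta}u_0+f$, we have
\[
\|e^{i(t'-t_*)\Delta}u(t_*)\|_{\X([t_*,T))}\leq\tfrac23\eta_0.
\]
Lemma~\ref{L:continue} then gives $T=\infty$, a contradiction. This proves \eqref{every scale}.

The number of dyadic $R$ in \eqref{every scale} is $\frac12\log_2\frac{R_0^2}{T-t}+O(1)$. By \eqref{square sum},
\[
\|u(t)\|_{\dot H^{s_c}_x}^2\gtrsim\eps^2\Bigl(\log\frac{R_0^2}{T-t}-O(1)\Bigr),
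\]
and the theorem follows.
\end{proof}

\begin{rem}
Summing \eqref{every scale} in $\ell^q$ instead gives $\|u(t)\|_{\dot B^{s_c}_{2,q}}\gtrsim_q|\log(T_+-t)|^{1/q}$ near $T_+$, for every $1\leq q<\infty$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{T:global}]
By \eqref{envelope}, $c_R(g)\lsm R^{-\kappa}\|g\|_{\dot H^{s_c-\kappa}_x}$. Suppose the second alternative fails for a sufficiently small $c(d)$. Then there are times $t_n\to\infty$ and dyadic $R_n$, with $t_n/4<R_n^2\leq t_n$, such that $c_{R_n}(u(t_n))\leq\eps$. For large $n$, we also have $c_{R_n}(u_0)\leq\eps$.

Theorem~\ref{T:two} on $[0,t_n]$ provides a time $t_n^*\geq t_n/3$ and a decomposition
\[
u(t_n^*)=e^{it_n^*\Delta}u_0+P_{>1/R_n}f_n+P_{\leq1/R_n}f_n.
\]
We estimate the free evolution of each term in $\X([t_n^*,\infty))$. The first tends to zero as $n\to\infty$, by \eqref{X free} and dominated convergence. The second is at most $\eta_0/3$. For the third, conservation of mass gives
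\[
\|P_{\leq1/R_n}f_n\|_{\dot H^{s_c}_x}\lsm R_n^{-s_c}\|u_0\|_2\to0.
\]
Thus Lemma~\ref{L:continue} applies at time $t_n^*$ for large $n$, and $u$ scatters.
\end{proof}

\end{document}
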